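\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ser}{ser}
\DeclareMathOperator{\mov}{mov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}

\title[Submodular Metrical Task Systems]{Submodular Metrical Task Systems:\\
Polylogarithmic Competitive Algorithms}
\author{Claude}
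\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the online problem of maintaining a subset of an $n$-element set under a stream of nonnegative \emph{submodular} costs, with a unit charge for every insertion and deletion. The best competitive ratio available so far, $O(n)$, comes from convex function chasing, where a linear dependence on the dimension is unavoidable. We show that submodularity brings the randomized ratio down to $O(\log^6 n)$, against a lower bound of $\Omega(\log n)$. The algorithm accepts hard constraints, needs no resource augmentation, and can be tuned to lose only a factor $1+\eps$ on the service cost of the offline path. The proof has two ingredients. One is a perturbation inequality for the Lov\'asz extension, obtained by exchanging random height functions for their minimum and maximum. The other is a jointly convex multiscale regularizer for the work function. The result is proved on the Boolean cube and then carried over to products of chains and to $\R^n$, where $T$ submodular functions, convex or not, can be chased in the $\ell_1$-norm with ratio $O(\log^6(2nT))$.
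\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

This paper concerns metrical task systems on the Boolean cube whose service costs are \emph{submodular}. Metrical task systems were introduced by Borodin, Linial and Saks \cite{BLS92} as a general model of online decision making. A player occupies a point of a metric space, is shown a cost function, and pays both for moving to a new point and for the value of the function there. The total is compared with the cost of the best path in hindsight. On a space with $M$ points, the optimal deterministic competitive ratio is $2M-1$, while the randomized one lies between $\Omega(\log M)$ and $O(\log^2 M)$; see \cite{BLS92}, \cite{BCR23} and \cite{BCLL21}.

When the states are the subsets of an $n$-element set, these results only give the ratio $O(n^2)$, and it is natural to look for structure in the costs. Submodular functions include cut capacities, coverage functions, matroid ranks and entropies, and they form the basic class of set functions that can be minimized efficiently (see \cite{Lovasz83}, \cite{Murota03}). Their online minimization has been studied by Hazan and Kale in \cite{HK12}, in terms of regret against a fixed set. With switching costs, the offline problem is again a submodular minimization; for cuts this is discussed by Bampis, Escoffier and Kononov in \cite{BEK19}. Competitive bounds for the \emph{maximization} of changing submodular objectives have been obtained by Buchbinder, Naor and Wajc in \cite{BNW25}.

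For minimization, the best competitive ratio known to us uses submodularity only through convexity. Passing to Lov\'asz extensions turns the problem into an instance of convex function chasing in $(\R^n,\|\cdot\|_1)$. The chasing problem goes back to Friedman and Linial \cite{FL93} and was first solved in all dimensions in \cite{BLLS19}. Sellke \cite{Sellke20} obtained the ratio $O(n)$ in every norm (see also \cite{AGGT21}), and Christianson \cite{Chr26} has recently shown that $\Omega(n)$ is necessary in every norm. This leads to the question, considered for instance in \cite{BLLS19} and \cite{BBLS23}, of which classes of requests escape the polynomial dependence on the dimension. Positive answers are known under growth or conditioning hypotheses (cf.\ \cite{CGW18}, \cite{AGG20}). Bhattacharya, Buchbinder, Levin and Saranurak \cite{BBLS23} gave a logarithmic ratio for packing and covering constraints, provided that these may be slightly violated. None of these results covers submodular costs, for which, to our knowledge, no ratio $o(n)$ was known.

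Here we answer this question for the whole class of nonnegative submodular functions, with the value $+\infty$ allowed. We construct a randomized algorithm with competitive ratio $O(\log^6 n)$ (cf.\ Theorem~\ref{thm.main} below). More precisely, for each $\eps\in(0,1]$ its expected cost can be made at most $1+\eps$ times the service cost, plus $O(\eps^{-1}\log^6 n)$ times the movement cost, of any offline path. Since the ratio is at least $\Omega(\log n)$, the problem is polylogarithmic up to the value of the exponent. In particular, Lov\'asz extensions of submodular functions can be chased deterministically with an exponentially smaller ratio than general convex functions. As for the work function algorithm, the guarantee is information-theoretic: we do not claim polynomial running time.

Submodularity of the requests is exploited through a perturbation inequality. By convexity, the Lov\'asz extension at the mean of a random set is at most the expected cost of that set. We show that this remains almost true when the mean is perturbed by a function with a small Lipschitz constant, the distance between two elements being the probability that the random set separates them. The key step adapts an induction of Razborov \cite{Razborov92}, who used it to bound submodular complexity measures by means of random Boolean functions (see also \cite{RZ21}). His argument needs complements of sets, which are not available here. We replace them by integer-valued height functions, and we combine the induction with the random-set argument of Feige, Mirrokni and Vondr\'ak \cite{FMV11}.

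It then suffices to follow the mean of a changing distribution up to such a perturbation, while moving little. Following the posterior mean of the offline optimum is the principle of Kesselheim, Molinaro, Patton and Singla \cite{KMPS26}, who apply it through the minimax theorem. We work instead with an explicit potential, in the spirit of the Burkholder method of \cite{FRS18}, and the distribution is the minimizer of a regularized work function (cf.\ \cite{ABBS10}). As in \cite{BCLL21}, the regularizer has one entropic term for each scale. In our case, however, the relevant metric lives on the ground set and changes with the distribution itself. It enters through soft versions of the exponentially shifted clusterings of \cite{MPX13}, balanced in the manner of matrix scaling \cite{Sinkhorn64}.

The paper is structured as follows. Subsection~\ref{sec.problem} defines the online problem, and Subsection~\ref{sec.lattice} sets up the lattice notation. The perturbation inequality is proved in Subsection~\ref{sec.perturbation}. Subsection~\ref{sec.rounding} introduces a map which removes small errors at no cost in movement, and Subsection~\ref{sec.regularizer} describes the regularizer. The algorithm and our main result, Theorem~\ref{thm.main}, are in Subsection~\ref{sec.main}. Section~\ref{sec.chains} treats products of chains and $\R^n$. Section~\ref{sec.remarks} comments on lower bounds, convex function chasing, weights and running time. The estimates on the regularizer are proved in Appendix~\ref{app}.\\

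{\bf Notation.} For a finite set $U$, elements of $\R^U$ are written as functions, $\ip{\cdot}{\cdot}$ is the standard inner product, and $\one_S$ is the indicator of $S\subseteq U$. The symbols $\wedge$ and $\vee$ stand for the pointwise minimum and maximum, and $\osc(z):=\max z-\min z$. We use the convention $0\cdot\infty=0$. No attempt is made to optimize numerical constants.

\section{The submodular task system}\label{sec.cube}

This section treats the problem on the Boolean cube. We first collect the three tools on which the algorithm is built, and then combine them.

\subsection{The online problem}\label{sec.problem}

Let $V$ be a set with $n\geq2$ elements, and let $S_0\subseteq V$ be an initial state. At each time $t=1,\dots,T$, a \emph{request} $f_t\colon 2^V\to[0,\infty]$ is revealed, after which the player chooses a state $S_t\subseteq V$. The horizon $T$ is not known in advance. The service cost and the movement cost of a path $\mathbf S=(S_0,\dots,S_T)$ are
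\[
\ser(\mathbf S):=\sum_{t=1}^T f_t(S_t)\qquad\text{and}\qquad
\mov(\mathbf S):=\sum_{t=1}^T|S_t\triangle S_{t-1}|.
\]

\begin{definition}[Competitiveness]
A randomized online algorithm is $c$-competitive if, for each sequence of requests fixed in advance and each path $\mathbf S^*$ starting at $S_0$, the path $\mathbf S$ of the algorithm satisfies
\[
\E\big[\ser(\mathbf S)+\mov(\mathbf S)\big]\leq c\,\big(\ser(\mathbf S^*)+\mov(\mathbf S^*)\big).
\]
\end{definition}

The only hypothesis on the requests is the following.

\begin{assumption}[Submodularity]\label{ass}
Each request $f$ is finite at some state and satisfies
\[
f(S\cap S')+f(S\cup S')\leq f(S)+f(S')\quad\text{for all } S,S'\subseteq V.
\]
\end{assumption}

\begin{example}[Minimum cut with migration]
The elements of $V$ are divided between a source and a sink. A request is a directed graph or hypergraph with capacities, and $f(S)$ is the capacity of the cut defined by $S$.
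\end{example}

\begin{example}[Shared costs and penalties]
Serving a set $S$ of clients has a nonnegative submodular cost $g(S)$, such as a coverage function or a matroid rank, and leaving out a client $u$ has a penalty $p(u)\geq0$. Then $f(S)=g(S)+\sum_{u\notin S}p(u)$ satisfies Assumption~\ref{ass}.
\end{example}

\begin{example}[Exact minimizers]
The minimizers of a submodular function are closed under union and intersection. Hence the function which is $0$ on them and $+\infty$ elsewhere satisfies Assumption~\ref{ass}. With such requests, the task is to maintain an exact minimizer of a changing function with competitive recourse.
\end{example}

\subsection{The lattice structure}\label{sec.lattice}

We add two terminals to the ground set and put
\[
U:=V\cup\{\bot,\top\},\qquad N:=n+2,\qquad L:=\lceil\log_2N\rceil,
\]
so that $L\geq2$ and $N\leq 2^L$. A state $S\subseteq V$ is from now on identified with $S\cup\{\top\}\subseteq U$, and $\mathcal S$ denotes the family of these sets. A request $f$ is extended to $2^U$ by the value $0$ at $\emptyset$ and at $U$, and by $+\infty$ at all other sets outside $\mathcal S$. Since $\emptyset$ and $U$ are comparable with every set, the extended function is still submodular. Its \emph{Lov\'asz extension} is
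\[
F(h):=\int_\R f(\{h>\theta\})\,d\theta\in[0,\infty],\qquad h\in\R^U.
\]
The definition gives $F(\one_S)=f(S)$ and $F(ah+c)=aF(h)$ for $a\geq0$ and $c\in\R$. Applying submodularity to the level sets, we also get
\begin{equation}\label{eq.submod}
F(h\wedge h')+F(h\vee h')\leq F(h)+F(h'),\qquad h,h'\in\R^U.
\end{equation}
Finally, the Lov\'asz extension of a submodular function is convex (see \cite{Lovasz83}, and Theorem~4.16 in \cite{Murota03} for functions with infinite values). Being positively homogeneous, $F$ is therefore subadditive.

Let $\mathcal P$ be the simplex of probability measures on $\mathcal S$. For $P\in\mathcal P$ we write $\ip fP:=\sum_Sf(S)P(S)$ and define
\[
d(u,v):=\sum_{S\in\mathcal S}P(S)\,|\one_S(u)-\one_S(v)|,\qquad
m(u):=\sum_{S\in\mathcal S}P(S)\,\one_S(u)=d(u,\bot).
\]
Thus $d$ is a pseudometric on $U$ bounded by $1$, and $m$ is the mean of $P$. Both depend linearly on $P$. We call $y\in\R^U$ \emph{$\alpha$-Lipschitz} if $|y(u)-y(v)|\leq\alpha\,d(u,v)$ for all $u,v\in U$.

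\subsection{The perturbation inequality}\label{sec.perturbation}

In this subsection $f$ is a fixed request. The \emph{atoms} of sets $Y_1,\dots,Y_k\subseteq U$ are the classes of the partition of $U$ that these sets generate.

\begin{lemma}\label{lem.atoms}
Let $Y_1,\dots,Y_k\in\mathcal S$ and $h:=\sum_{i=1}^k\one_{Y_i}$. If $z\in\R^U$ is constant on each atom and $\osc(z)\leq\beta\leq1$, then
\[
F(h+z)\leq(1+3\beta)\sum_{i=1}^kf(Y_i).
\]
\end{lemma}

\begin{proof}
Write $\Sigma:=\sum_if(Y_i)$, which we may assume to be finite.

\emph{Step 1: a random perturbation.} For $0\leq i\leq k$, let $h_i:=\sum_{l\leq i}\one_{Y_l}$, and let $B_i$ be a uniformly random union of atoms of $Y_1,\dots,Y_i$. We claim that
\begin{equation}\label{eq.random}
\E F(h_i+\one_{B_i})\leq\sum_{l\leq i}f(Y_l).
\end{equation}
For $i=0$ the only atom is $U$, so that both sides vanish. For $i\geq1$, take independent copies $B$ and $B'$ of $B_{i-1}$ and set
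\[
g:=h_{i-1}+\one_B,\qquad g':=h_{i-1}+\one_{B'}+2\cdot\one_{Y_i}-1.
\]
We have $g'\geq g$ on $Y_i$ and $g'\leq g$ outside $Y_i$. Consequently,
\[
g\vee g'=h_i+\one_{(B'\cap Y_i)\cup(B\setminus Y_i)},\qquad
(g\wedge g')+1=h_i+\one_{(B\cap Y_i)\cup(B'\setminus Y_i)}.
\]
Each of these two functions has the law of $h_i+\one_{B_i}$, because the two parts into which $Y_i$ splits an atom receive independent fair bits. By \eqref{eq.submod} and subadditivity,
\[
2\,\E F(h_i+\one_{B_i})\leq\E F(g)+\E F(g')\leq2\,\E F(h_{i-1}+\one_{B_{i-1}})+2f(Y_i),
\]
and \eqref{eq.random} follows by induction.

\emph{Step 2: a given union of atoms.} By \eqref{eq.submod}, the set function $G(A):=F(h+\one_A)$ is submodular, and it is nonnegative. Let $Z$ be a union of atoms and $B:=B_k$. The sets $B':=B\triangle Z$ and $B'':=B\triangle(U\setminus Z)$ have the same law as $B$, and
\[
B\cup B'=Z\cup B,\qquad (Z\cup B)\cap(Z\cup B'')=Z.
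\]
It follows that $G(Z)\leq2\,\E G(Z\cup B)\leq4\,\E G(B)\leq4\Sigma$.

\emph{Step 3: the general case.} After subtracting a constant, we have $0\leq z\leq\beta$. Then
\[
h+z=(1-\beta)h+\int_0^\beta\big(h+\one_{\{z>s\}}\big)\,ds
\]
is a finite convex combination. Since $F(h)\leq\Sigma$, convexity and Step 2 give $F(h+z)\leq(1-\beta)\Sigma+4\beta\Sigma$.
\end{proof}

Sampling from $P$ at all scales, we pass from functions that are constant on atoms to Lipschitz functions.

\begin{proposition}\label{prop.perturbation}
Let $P\in\mathcal P$, and let $y$ be $\alpha$-Lipschitz with $16\alpha L^2\leq1$. Then there exists $y'\in\R^U$ with $\|y'-y\|_\infty\leq2\alpha2^{-L}$ and
\[
F(m+y')\leq(1+48\alpha L^2)\,\ip fP.
\]
\end{proposition}

\begin{proof}
Let $Y_1,Y_2,\dots$ be independent samples from $P$. For $1\leq s\leq L$, set $k_s:=4L2^s$ and let $\Pi_s$ be the partition into the atoms of $Y_1,\dots,Y_{k_s}$. Let $\Pi_0:=\{U\}$. Denote by $\mathcal G$ the event that, for each $0\leq s\leq L$, all atoms of $\Pi_s$ have $d$-diameter at most $2^{-s}$. For $s\geq1$, two points at distance larger than $2^{-s}$ share an atom of $\Pi_s$ with probability at most $e^{-4L}$. Hence $\mathcal G$ fails with probability at most $LN^2e^{-4L}\leq2^{-L}$.

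Let $y_s$ be obtained by averaging $y$ over each atom of $\Pi_s$, and put $z_s:=(y_s-y_{s-1})\one_{\mathcal G}$ for $1\leq s\leq L$. The function $z_s$ is constant on the atoms of $\Pi_s$. Moreover $\|z_s\|_\infty\leq\alpha2^{1-s}$, since $y_s(u)$ and $y_{s-1}(u)$ are averages of $y$ over subsets of the same atom of $\Pi_{s-1}$. Therefore $\osc(k_sLz_s)\leq16\alpha L^2$. Lemma~\ref{lem.atoms}, applied to each realization, yields
\[
F\Big(\frac1{k_s}\sum_{i\leq k_s}\one_{Y_i}+Lz_s\Big)\leq(1+48\alpha L^2)\,\frac1{k_s}\sum_{i\leq k_s}f(Y_i).
\]
We take expectations and average over $s$. Since $F$ is convex and $y_0$ is a deterministic constant, this proves the desired inequality for $y':=y_0+\sum_{s=1}^L\E z_s$. Finally,
\[
y'-y=\E\big[(y_L-y)\one_{\mathcal G}+(y_0-y)\one_{\mathcal G^c}\big],
\]
and each of the two terms contributes at most $\alpha2^{-L}$ in the supremum norm.
\end{proof}

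\subsection{The rounding map}\label{sec.rounding}

Since requests may be infinite, the small error in Proposition~\ref{prop.perturbation} cannot be ignored. We remove it with the proximal map of the clustering penalty of \cite{She10}. Given $\tau>0$ and $x\in\R^U$, let $\sigma(x)$ be the unique minimizer of
\[
\mathcal E_x(z):=\frac12\|z-x\|_2^2+\tau\sum_{\{u,v\}\subseteq U}|z(u)-z(v)|,\qquad z\in\R^U.
\]

\begin{lemma}\label{lem.rounding}
For all $x,x'\in\R^U$ and each request $f$, the following hold:
\begin{enumerate}
\item[(i)] $\|\sigma(x)-x\|_\infty\leq N\tau$;
\item[(ii)] $\|\sigma(x)-\sigma(x')\|_1\leq\|x-x'\|_1$;
\item[(iii)] if $\|x-x'\|_\infty\leq\tau$, then $F(\sigma(x))\leq F(x')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z:=\sigma(x)$. By optimality, there are numbers $s_{uv}=-s_{vu}\in[-1,1]$, with $s_{uv}=1$ whenever $z(u)>z(v)$, such that
\begin{equation}\label{eq.prox}
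x(u)=z(u)+\tau\sum_{v\neq u}s_{uv},\qquad u\in U.
\end{equation}
This gives (i), and it shows that $\sigma$ preserves the sum of the coordinates.

\emph{Proof of (ii).} We combine the comparison argument of Topkis \cite{Topkis78} with an observation of Crandall and Tartar \cite{CT80}. Suppose first that $x\leq x'$, and let $z':=\sigma(x')$. A term-by-term comparison shows that
\[
\mathcal E_x(z\wedge z')+\mathcal E_{x'}(z\vee z')\leq\mathcal E_x(z)+\mathcal E_{x'}(z').
\]
Hence $z\wedge z'$ minimizes $\mathcal E_x$, and uniqueness gives $z\leq z'$. Thus $\sigma$ is order preserving. For general $x$ and $x'$, it follows that $|\sigma(x)-\sigma(x')|\leq\sigma(x\vee x')-\sigma(x\wedge x')$ pointwise. The coordinates of the right-hand side sum to $\|x-x'\|_1$.

\emph{Proof of (iii).} For $\emptyset\neq S\subsetneq U$, let $g_h(S):=(\min_Sh-\max_{U\setminus S}h)^+$, so that $F(h)=\sum_Sg_h(S)f(S)$. Suppose that $g_z(S)>0$, and take $u\in S$ and $v\notin S$. Then
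\[
\sum_{w\neq u}s_{uw}\geq(N-|S|)-(|S|-1),\qquad
\sum_{w\neq v}s_{vw}\leq-|S|+(N-|S|-1).
\]
By \eqref{eq.prox}, $x(u)-x(v)\geq z(u)-z(v)+2\tau$, and so $x'(u)-x'(v)\geq z(u)-z(v)$. We conclude that $g_{x'}(S)\geq g_z(S)$ for every $S$, which proves the claim because $f\geq0$.
\end{proof}

\subsection{The regularizer}\label{sec.regularizer}

Fix $0<\eta\leq1/L$, and consider the scales
\[
r_j:=2^{j-L},\qquad R_j:=10Lr_j,\qquad j=0,\dots,L+1.
\]
Let $\mathcal B$ be the set of all $b=(b_1,\dots,b_L)$ with $b_k\in[-2L,0]^U$, and put $\mathcal K:=[-1,1]^U\times\mathcal P\times\mathcal B$. For $(\lambda,P,b)\in\mathcal K$ and $1\leq k\leq L$, we define a Markov kernel on $U$ by
\[
A_k(u,v):=\frac{e^{b_k(v)-d(u,v)/r_k}}{Z_k(u)},\qquad
Z_k(u):=\sum_{v\in U}e^{b_k(v)-d(u,v)/r_k}.
\]
Each $u\in U$ chooses independent \emph{centers} $c_1,\dots,c_L$, where $c_k$ has law $A_k(u,\cdot)$. We write $\E_u$ for the corresponding expectation and set $\EE:=\sum_{u\in U}\E_u$. Conditional expectations $\EE[\,\cdot\mid\cdot\,]$ are those for a uniformly distributed $u$. Let $\omega_0:=(u,c_1,\dots,c_L)$ and $\omega_j:=(c_j,\dots,c_L)$ for $1\leq j\leq L$, and define
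\[
z_j:=\EE[\lambda(u)\mid\omega_j]\in[-1,1],\qquad Q_j:=\EE z_j^2,\qquad j=0,\dots,L.
\]
Next, we introduce the averaged distances
\[
\rho_j(u):=\sum_{k=j}^L2^{j-k-1}d(u,c_k)\quad(1\leq j\leq L),\qquad\rho_{L+1}(u):=d(u,\bot)=m(u).
\]
For fixed centers, each $\rho_j$ is $1$-Lipschitz. For $1\leq i<j\leq L+1$, set $\Delta_{ij}:=\rho_j(u)-\rho_j(c_i)$. With the weights $a_j:=1/L$ for $j\leq L$ and $a_{L+1}:=1$, let
\begin{align*}
\Gamma&:=-\sum_{1\leq i<j\leq L+1}a_jR_i\,\EE\cos(\Delta_{ij}/R_i),\\
\Psi&:=\sum_{k=1}^Lr_k\sum_{u\in U}\big(\log Z_k(u)-2b_k(u)\big)+\|m\|_2^2+\frac1N\|d\|_2^2,
\end{align*}
where $\|d\|_2^2:=\sum_{u,v}d(u,v)^2$. The \emph{regularizer} is
\begin{equation}\label{eq.H}
H(\lambda,P,b):=-\ip\lambda m+\frac\eta2\sum_{j=0}^Lr_jQ_j+\frac{C_1L}\eta\,\Gamma+\frac{C_2L^2}\eta\,\Psi,
\end{equation}
with the constants $C_0:=4\cdot10^5$, $C_1:=40C_0$ and $C_2:=400C_1$. These formulas make sense for arbitrary real values of $\lambda$, $P$ and $b$, and they define a smooth function. We also set
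\[
K:=9C_2L^3/\eta.
\]

The position of the player will be $-\nabla_\lambda H$, and the terms in \eqref{eq.H} have the following roles. The first one makes the position follow the mean, but it is not jointly convex. The terms $Q_j$ add convexity in $\lambda$ while changing the position only by a Lipschitz function, up to a small error. The term $\Gamma$ adds the matching convexity in $P$, and $\Psi$ absorbs the errors caused by the dependence of the kernels on $P$. The shifts $b$ prevent any element from being the center of many others. The precise statement is the next proposition, which is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop.H}
The regularizer has the following properties.
\begin{enumerate}
\item[(i)] $H$ is convex on $\mathcal K$.
\item[(ii)] At each point of $\mathcal K$, the vector $x:=-\nabla_\lambda H$ satisfies $\|x-m\|_\infty\leq2\eta$, and there is an $8\eta L$-Lipschitz function $y$ with $\|x-m-y\|_\infty\leq\eta2^{-L}$. If $\lambda=0$, then $x=m$.
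\item[(iii)] If $(\lambda,P,b)\in\mathcal K$ and $b$ minimizes $H(\lambda,P,\cdot)$ over $\mathcal B$, then $D:=\nabla_PH(\lambda,P,b)\in\R^{\mathcal S}$ satisfies $|D(S)-D(S')|\leq K|S\triangle S'|$ for all $S,S'\in\mathcal S$.
\end{enumerate}
\end{proposition}

\subsection{Construction and analysis of the algorithm}\label{sec.main}

We use work functions in which movement is charged at rate $K$. Let $W_0$ be $0$ at $S_0$ and $+\infty$ elsewhere, and define
\[
\overline W_t(S):=\min_{S'\in\mathcal S}\big(W_t(S')+K|S\triangle S'|\big),\qquad W_{t+1}:=\overline W_t+f_{t+1}.
\]
Each $W_t$ is finite at some state. Points $(\lambda_t,P_t,b_t)\in\mathcal K$ and positions $x_t\in\R^U$ are chosen as follows:
\begin{itemize}
\item $\lambda_0:=0$, $P_0:=\delta_{S_0}$, and $b_0$ minimizes $H(0,P_0,\cdot)$ over $\mathcal B$;
\item for $t\geq1$, $(\lambda_t,P_t,b_t)$ minimizes $\ip{W_t}P+H(\lambda,P,b)+\ip\lambda{x_{t-1}}$ over $\mathcal K$;
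\item for $t\geq0$, $x_t:=-\nabla_\lambda H(\lambda_t,P_t,b_t)$.
\end{itemize}
The minimizers exist by compactness, and ties are broken by a fixed rule. Observe that $x_t$ depends only on $f_1,\dots,f_t$, and that $x_0=\one_{S_0}$.

\begin{lemma}\label{lem.potential}
For each path $\mathbf S^*$ starting at $S_0$, we have
\[
\sum_{t=1}^T\big(\ip{f_t}{P_t}+\|x_t-x_{t-1}\|_1\big)\leq\ser(\mathbf S^*)+2K\mov(\mathbf S^*).
\]
\end{lemma}

\begin{proof}
Let $H_t$ and $D_t$ be the values of $H$ and $\nabla_PH$ at $(\lambda_t,P_t,b_t)$, and set
\[
G_t:=\ip{W_t}{P_t}+H_t+\ip{\lambda_t}{x_t}.
\]
We examine the first-order conditions in the three variables. For $t\geq1$, the one in $\lambda$ says that $\lambda_t$ maximizes $\ip\cdot{x_t-x_{t-1}}$ over $[-1,1]^U$; that is,
\begin{equation}\label{eq.foc1}
\ip{\lambda_t}{x_t-x_{t-1}}=\|x_t-x_{t-1}\|_1.
\end{equation}
The one in $P$ reads $W_t(S)+D_t(S)\geq\ip{W_t+D_t}{P_t}$ for all $S\in\mathcal S$, and this also holds for $t=0$. Since $D_t$ is $K$-Lipschitz by Proposition~\ref{prop.H}(iii), we deduce that
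\begin{equation}\label{eq.foc2}
\overline W_t(S)+D_t(S)\geq\ip{W_t+D_t}{P_t}\quad\text{for all }S\in\mathcal S.
\end{equation}
The condition in $b$, together with the convexity of $H$, gives
\begin{equation}\label{eq.foc3}
H(\lambda,P,b)\geq H_t-\ip{\lambda-\lambda_t}{x_t}+\ip{D_t}{P-P_t}\quad\text{on }\mathcal K.
\end{equation}
Integrating \eqref{eq.foc2} against $P$ and using \eqref{eq.foc3}, we find
\begin{equation}\label{eq.G}
G_t\leq\ip{\overline W_t}P+H(\lambda,P,b)+\ip\lambda{x_t}\quad\text{on }\mathcal K,\text{ for all }t\geq0.
\end{equation}

We now use \eqref{eq.G} twice. At the point $(\lambda_{t+1},P_{t+1},b_{t+1})$ it yields, in view of \eqref{eq.foc1},
\[
\ip{f_{t+1}}{P_{t+1}}+\|x_{t+1}-x_t\|_1\leq G_{t+1}-G_t.
\]
Hence the sum in the statement is at most $G_T-G_0$. Next, let $S:=S_T^*$ and let $b^*$ minimize $H(0,\delta_S,\cdot)$ over $\mathcal B$. At the point $(0,\delta_S,b^*)$, inequality \eqref{eq.G} gives
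\[
G_T\leq\overline W_T(S)+H(0,\delta_S,b^*)\leq\ser(\mathbf S^*)+K\mov(\mathbf S^*)+H(0,\delta_S,b^*).
\]
Finally, the tangent inequality for $H$ at $(0,\delta_S,b^*)$ and Proposition~\ref{prop.H}(iii) show that
\[
G_0=H(0,\delta_{S_0},b_0)\geq H(0,\delta_S,b^*)-K|S\triangle S_0|.
\]
Since $|S\triangle S_0|\leq\mov(\mathbf S^*)$, the claim follows.
\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{thm.main}
There is an absolute constant $C$ with the following property. For each $\eps\in(0,1]$ there exists a randomized online algorithm such that, for all requests satisfying Assumption~\ref{ass} and each path $\mathbf S^*$ starting at $S_0$,
\[
\E\big[\ser(\mathbf S)+\mov(\mathbf S)\big]\leq(1+\eps)\ser(\mathbf S^*)+\frac{C\log^6n}\eps\,\mov(\mathbf S^*).
\]
In particular, there exists an $O(\log^6n)$-competitive algorithm.
\end{theorem}

\begin{proof}
We choose
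\[
\eta:=\frac\eps{1000L^3},\qquad\tau:=17\eta L2^{-L},\qquad\delta:=18\eta L,
\]
and round the positions by thresholding, as in \cite{HK12}. The algorithm draws a single number $\theta$ uniformly from $(\delta,1-\delta)$ and plays
\[
S_t:=\{u\in U:\sigma(x_t)(u)>\theta\}.
\]
Let $m_t$ be the mean of $P_t$. By Lemma~\ref{lem.rounding}(i) and Proposition~\ref{prop.H}(ii), $\|\sigma(x_t)-m_t\|_\infty\leq17\eta L+2\eta\leq\delta$. Hence $S_t$ contains $\top$ but not $\bot$, and for $t=0$ the rule returns the initial state.

Lemma~\ref{lem.rounding}(ii) bounds the movement:
\[
\E|S_t\triangle S_{t-1}|\leq\frac{\|\sigma(x_t)-\sigma(x_{t-1})\|_1}{1-2\delta}\leq\frac{\|x_t-x_{t-1}\|_1}{1-2\delta}.
\]
For the service cost, let $y$ be given by Proposition~\ref{prop.H}(ii) at $(\lambda_t,P_t,b_t)$. We apply Proposition~\ref{prop.perturbation} with $\alpha=8\eta L$, which is allowed since $16\alpha L^2=0.128\,\eps$. The resulting $y'$ satisfies $\|x_t-(m_t+y')\|_\infty\leq(\eta+2\alpha)2^{-L}\leq\tau$. Writing $F_t$ for the Lov\'asz extension of $f_t$, we obtain from Lemma~\ref{lem.rounding}(iii) that
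\[
\E f_t(S_t)\leq\frac{F_t(\sigma(x_t))}{1-2\delta}\leq\frac{F_t(m_t+y')}{1-2\delta}\leq\frac{1+0.384\,\eps}{1-2\delta}\,\ip{f_t}{P_t}.
\]
As $2\delta\leq0.009\,\eps$, the last fraction is at most $1+\eps$. Summing over $t$ and using Lemma~\ref{lem.potential}, we arrive at
\[
\E\big[\ser(\mathbf S)+\mov(\mathbf S)\big]\leq(1+\eps)\big(\ser(\mathbf S^*)+2K\mov(\mathbf S^*)\big).
\]
Since $K=9000\,C_2L^6/\eps$, the proof is complete.
\end{proof}

\begin{remark}\label{rem.feasible}
There is always a path of finite cost. Hence the algorithm almost surely chooses states at which the requests are finite; that is, hard constraints are met exactly.
\end{remark}

\section{Submodular task systems on products of chains}\label{sec.chains}

We now let each coordinate take more than two values. The states form a sublattice $X$ of $\R^n$ and movement is measured by $\|\cdot\|_1$. A request is a function $f\colon X\to[0,\infty]$ which is finite somewhere and satisfies $f(x\wedge x')+f(x\vee x')\leq f(x)+f(x')$. Such a function need not be convex in any sense.

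\subsection{Finite chains}

\begin{proposition}\label{prop.grid}
On $X=\{0,\dots,M\}^n$, with $M\geq1$, there exists an $O(\log^6(2nM))$-competitive randomized algorithm.
\end{proposition}

\begin{proof}
The map $x\mapsto\{(i,k):1\leq k\leq x(i)\}$ sends $X$ isometrically into the subsets of a set with $nM$ elements, and it turns $\wedge$ and $\vee$ into $\cap$ and $\cup$. Extending each request by $+\infty$ outside the image, we obtain requests satisfying Assumption~\ref{ass}. The claim follows from Theorem~\ref{thm.main} and Remark~\ref{rem.feasible} (after adding a dummy element if $nM=1$).
\end{proof}

\subsection{The whole space}

\begin{theorem}\label{thm.continuous}
Let $X=\R^n$, and assume that the requests are lower semicontinuous. Then there exists a randomized online algorithm, which does not know the horizon, whose expected cost on $T$ requests is at most $O(\log^6(2nT))$ times the offline optimum.
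\end{theorem}

\begin{proof}
We may start at the origin. Let $o_t$ be the optimal cost for the first $t$ requests. It is finite, nondecreasing in $t$, and attained by lower semicontinuity. As long as $o_t=0$, staying at the origin costs nothing, and we do so. Afterwards, we call $(k,i)$ the \emph{current pair} at time $t$ if $k=\lceil\log_2o_t\rceil$ and $i\geq0$ is the least integer with $t\leq T_i:=(2n)^{2^i}$. Each pair is current during an interval of times, possibly empty.

Fix a pair, and let $t$ be the last time at which it is current. Put $\delta:=2^k/(nT_i)$ and, for $z\in\{-nT_i,\dots,nT_i\}^n$, define
\[
g_s(z):=\min\{f_s(x):x\in\delta z+[0,\delta]^n\}.
\]
If $x$ and $x'$ lie in the cells of $z$ and $z'$, then $x\wedge x'$ and $x\vee x'$ lie in the cells of $z\wedge z'$ and $z\vee z'$. Hence $g_s$ is submodular. An optimal path for the first $t$ requests stays in $[-2^k,2^k]^n$. Rounding it down to the grid, we get a path whose cost, with requests $g_s$ and distance $\delta\|\cdot\|_1$, is at most $o_t+\delta nt\leq2^{k+1}$. In particular, $g_1,\dots,g_t$ are finite somewhere.

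Let $\mathcal A_{k,i}$ be the algorithm which runs Proposition~\ref{prop.grid} on the requests $g_s/\delta$, and which at time $s$ occupies a minimizer of $f_s$ in the selected cell. Moving inside the cells adds at most $2n\delta t\leq2^{k+1}$ to its cost. Its expected cost up to time $t$ is therefore $O(2^k\log^6T_i)$.

At each time, our algorithm occupies the position of $\mathcal A_{k,i}$ for the current pair, where $\mathcal A_{k,i}$ is simulated from time $0$. Each change of pair can be routed through the origin. Thus the total cost is at most twice the sum of the costs of the algorithms that are used, each counted up to the last time at which it is current. If $(k^*,i^*)$ is the final pair, this sum has expectation
\[
\sum_{k\leq k^*}\sum_{i\leq i^*}O(2^k\log^6T_i)=O(2^{k^*}\log^6T_{i^*}).
\]
We conclude by noting that $2^{k^*}\leq2o_T$ and $T_{i^*}\leq\max\{2n,T^2\}$.
\end{proof}

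\begin{remark}
Theorem~\ref{thm.continuous} covers the chasing of arbitrary nonempty closed sublattices of $\R^n$. Examples are the polyhedra cut out by inequalities $a\,x(i)-a'x(j)\leq c$ with $a,a'\geq0$.
\end{remark}

\section{Concluding remarks and further extensions}\label{sec.remarks}

We close with some comments on the sharpness and the scope of Theorem~\ref{thm.main}.

\subsection{On lower bounds}

Enumerate $V$, and consider requests that are finite only on the chain formed by its $n+1$ initial segments. Every such function is submodular. Hence our problem contains the general metrical task system on $n+1$ equally spaced points of a line. On every metric space with $n+1$ points, the competitive ratio of task systems is at least $2n+1$ for deterministic algorithms \cite{BLS92} and $\Omega(\log n)$ for randomized ones \cite{BCR23}. Thus randomization is essential in Theorem~\ref{thm.main}, and the optimal ratio lies between $\Omega(\log n)$ and $O(\log^6n)$. We do not determine the exponent. The same example shows that, without convexity, the ratio in Theorem~\ref{thm.continuous} cannot be bounded in terms of $n$ alone.

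\subsection{On convex function chasing}

Suppose that the player moves in $([0,1]^V,\|\cdot\|_1)$ and that the requests are the convex functions $\hat f_t(p):=\int_0^1f_t(\{p>s\})\,ds$, with $f_t$ as in Assumption~\ref{ass}. Given the initial point $p_0$, let $\mathbf S^s$ be the random path produced by Theorem~\ref{thm.main} from the initial state $\{p_0>s\}$, and play the deterministic point
\[
p_t:=\int_0^1\E\,\one_{S_t^s}\,ds.
\]
By convexity, the cost of this path is at most the average over $s$ of the expected costs of $\mathbf S^s$. On the other hand, the cost of any offline path $(p_t^*)$ equals the average over $s$ of the costs of the paths $(\{p_t^*>s\})$. Therefore these functions can be chased deterministically with ratio $O(\log^6n)$. For general convex requests the ratio in the same norm is of order $n$, by \cite{Sellke20} and \cite{Chr26}.

\subsection{On weighted movement costs}

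Suppose that changing the element $u$ costs $w(u)>0$, normalized so that $\min w=1$. Replace $u$ by $\lceil w(u)\rceil$ copies, and give the value $+\infty$ to each set which separates two copies of the same element. This preserves submodularity and changes distances by a factor of at most $2$. Theorem~\ref{thm.main} then yields the ratio $O(\log^6\|w\|_1)$. We do not know whether the dependence on the weights can be removed.

\subsection{On the running time}

Each step of the algorithm solves a convex program over the distributions on $2^n$ states. Whether a polylogarithmic ratio can be achieved in polynomial time, with access to the requests through a value oracle, is left open.

\appendix

\section{Some results on the regularizer}\label{app}

This appendix proves Proposition~\ref{prop.H}. We fix a point $(\lambda,P,b)\in\mathcal K$ and begin with two properties of the kernels. First, $A_i(u,v)\leq A_i(u,v)/A_i(u,u)\leq e^{2L-d(u,v)/r_i}$, so that
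\begin{equation}\label{eq.far}
A_i(u,v)\leq e^{-8L}\quad\text{if }d(u,v)>R_i.
\end{equation}
Second, for $1\leq j\leq L$, the probability that $u$ chooses $\omega_j$ is proportional to $e^{\ell_j(u)}$, where
\[
\ell_j(u):=\sum_{k\geq j}b_k(c_k)-\frac2{r_j}\rho_j(u).
\]
Denote by $p^j_{uv}$ the density of the law of $\omega_j$ under $\E_v$ with respect to its law under $\E_u$. Since $\rho_j$ is $1$-Lipschitz, $|\log p^j_{uv}|\leq4d(u,v)/r_j$. Hence
\begin{equation}\label{eq.density}
|p^j_{uv}-1|\leq8d(u,v)/r_j\leq2\quad\text{if }d(u,v)\leq r_j/4.
\end{equation}

Now fix a direction $(\dot\lambda,\dot P,\dot b)$. Dots denote derivatives at the given point along the straight line with this direction. The quantities $\lambda$, $d$, $m$, $\Delta_{ij}$ and $\ell_j$ are affine along the line. For $1\leq j\leq L$, let
\[
\xi_j(u):=\dot\ell_j(u)-\E_u\dot\ell_j(u),
\]
which is a function of $\omega_j$ and equals the derivative of its log-probability under $\E_u$. Inside $\EE$ and $\E_u$ we abbreviate it to $\xi_j$. If $\varphi$ is a function of $(u,\omega_j)$ which varies smoothly along the line, then $X:=\EE\varphi$ satisfies
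\begin{equation}\label{eq.second}
\dot X=\EE[\dot\varphi+\xi_j\varphi],\qquad
\ddot X=\EE\big[\ddot\varphi+2\xi_j\dot\varphi+(\xi_j^2-\E_u\xi_j^2)\varphi\big].
\end{equation}
We measure the variation of the kernels by
\[
I_k:=\sum_{u\in U}\Var_u\Big(\dot b_k(c_k)-\frac{\dot d(u,c_k)}{r_k}\Big),\qquad
\bar I_j:=\EE\xi_j^2=\sum_{k\geq j}I_k,\qquad I:=\sum_{k=1}^Lr_kI_k,
\]
where the formula for $\bar I_j$ uses the independence of the centers. Since the scales are geometric,
\begin{equation}\label{eq.geometric}
\sum_{j=1}^Lr_j\bar I_j\leq2I.
\end{equation}
The second derivative of $\sum_u\log Z_k(u)$ is $I_k$, and therefore
\begin{equation}\label{eq.Psi}
\ddot\Psi=I+2\|\dot m\|_2^2+\frac2N\|\dot d\|_2^2.
\end{equation}
We also set
\[
J_{ij}:=\EE\dot\Delta_{ij}^2,\qquad J:=\sum_{1\leq i<j\leq L+1}\frac{a_jJ_{ij}}{r_i},
\]
and we note that $\sum_{j>i}a_j\leq2$ for each $i\geq1$.

\begin{lemma}\label{lem.Gamma}
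We have $\ddot\Gamma\geq\dfrac J{40L}-240LI-\dfrac1N\|\dot d\|_2^2$.
\end{lemma}

\begin{proof}
Fix $i<j$ and let $\varphi:=-R_i\cos(\Delta_{ij}/R_i)$, a function of $(u,\omega_i)$. Then
\[
|\varphi|\leq R_i,\qquad|\dot\varphi|\leq|\dot\Delta_{ij}|,\qquad
\ddot\varphi=\frac{\dot\Delta_{ij}^2}{R_i}\cos(\Delta_{ij}/R_i).
\]
Since $|\Delta_{ij}|\leq d(u,c_i)$, the cosine is at least $1/2$ when $d(u,c_i)\leq R_i$. The event $\{d(u,c_i)>R_i\}$ has $\EE$-measure at most $N^2e^{-8L}$ by \eqref{eq.far}, and $\dot\Delta_{ij}^2\leq4\|\dot d\|_2^2$ everywhere. Thus
\[
\EE\ddot\varphi\geq\frac{J_{ij}}{2R_i}-\frac{6N^2e^{-8L}}{R_i}\|\dot d\|_2^2.
\]
Moreover, $2|\xi_i\dot\varphi|\leq\dot\Delta_{ij}^2/(4R_i)+4R_i\xi_i^2$. By \eqref{eq.second}, the second derivative of $\EE\varphi$ is at least
\[
\frac{J_{ij}}{4R_i}-6R_i\bar I_i-\frac{6N^2e^{-8L}}{R_i}\|\dot d\|_2^2.
\]
We multiply by $a_j$ and sum over $i<j$. The claim follows from \eqref{eq.geometric}, from $\sum_{i=1}^L1/R_i\leq2^L$, and from $12N^32^L\leq e^{8L}$.
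\end{proof}

We turn to the terms $Q_j$. Define
\[
q_j:=\EE\Big[\EE[\dot\lambda(u)\mid\omega_j]^2\Big]\quad(0\leq j\leq L),\qquad
\gamma_j(u):=\E_u[\xi_jz_j]\quad(1\leq j\leq L).
\]

\begin{lemma}\label{lem.Q}
We have $\ddot Q_0\geq q_0$, and $\ddot Q_j\geq q_j+4\ip{\dot\lambda}{\gamma_j}-14\bar I_j$ for $1\leq j\leq L$.
\end{lemma}

\begin{proof}
The first claim holds because $Q_0=\|\lambda\|_2^2$ and $q_0=\|\dot\lambda\|_2^2$. For the second, we drop the index $j$ and write $\lambda$ for $\lambda(u)$. For every function $\psi$ of $\omega$,
\begin{equation}\label{eq.orth}
\EE[(\lambda-z)\psi]=0.
\end{equation}
Differentiating this identity, we get $\dot z=\EE[\dot\lambda+\xi(\lambda-z)\mid\omega]$. As $|\lambda-z|\leq2$, it follows that $q\leq2\,\EE\dot z^2+8\bar I$.

By \eqref{eq.orth}, $Q=\EE\varphi$ with $\varphi:=2\lambda z-z^2$. We have $|\varphi|\leq3$ and
\[
\dot\varphi=2\dot\lambda z+2(\lambda-z)\dot z,\qquad
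\ddot\varphi=4\dot\lambda\dot z-2\dot z^2+2(\lambda-z)\ddot z.
\]
We insert these expressions into \eqref{eq.second}. The term containing $\ddot z$ vanishes by \eqref{eq.orth}, and $\EE[\dot z(\dot\lambda+\xi(\lambda-z))]=\EE\dot z^2$. Hence
\[
\ddot Q=2\,\EE\dot z^2+4\ip{\dot\lambda}\gamma+\EE\big[(\xi^2-\E_u\xi^2)\varphi\big]
\geq q-8\bar I+4\ip{\dot\lambda}\gamma-6\bar I.\qedhere
\]
\end{proof}

The cross terms $\ip{\dot\lambda}{\gamma_j}$ and $\ip{\dot\lambda}{\dot m}$ will be estimated scale by scale. For $g\in\R^U$, set
\[
\mathcal V_i(g):=\EE\big(g(u)-\EE[g(u)\mid\omega_i]\big)^2\quad(1\leq i\leq L),\qquad
\mathcal V_{L+1}(g):=\|g\|_2^2.
\]
Each $\sqrt{\mathcal V_i}$ is a seminorm. Since conditional expectation is an orthogonal projection,
\begin{equation}\label{eq.V}
\mathcal V_i(g)\leq\|g\|_2^2\qquad\text{and, for }i\leq L,\qquad
\mathcal V_i(g)\leq\EE\big(g(u)-g(c_i)\big)^2.
\end{equation}

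\begin{lemma}\label{lem.gamma}
For $1\leq i\leq L+1$ and $1\leq j\leq L$, we have
\[
r_j^2\,\mathcal V_i(\gamma_j)\leq513\,(r_j\wedge R_i)^2\,\bar I_j+288\,J_{ij},
\]
where $J_{ij}:=0$ for $i\geq j$.
\end{lemma}

\begin{proof}
Since $|z_j|\leq1$, we have $\|\gamma_j\|_2^2\leq\bar I_j$. By \eqref{eq.V}, this settles the case $r_j\leq4R_i$. Assume now that $r_j>4R_i$, so that $i<j$. We use the second bound in \eqref{eq.V} and distinguish near and far values $v$ of $c_i$.

Let $d(u,v)\leq R_i$, and put $\Delta:=\rho_j(u)-\rho_j(v)$ and $\zeta:=z_j-\E_vz_j$, both viewed as functions of $\omega_j$. Then $|\zeta|\leq2$, and $\xi_j(v)$ differs from $\xi_j(u)+2\dot\Delta/r_j$ by a constant. As $\E_v\zeta=0$, $\E_v\xi_j(v)=0$ and $\E_u\xi_j(u)=0$, we can write
\[
\gamma_j(v)=\E_u\Big[p^j_{uv}\Big(\xi_j(u)+\frac{2\dot\Delta}{r_j}\Big)\zeta\Big],\qquad
\gamma_j(u)=\E_u[\xi_j(u)\zeta].
\]
By \eqref{eq.density}, it follows that $r_j|\gamma_j(u)-\gamma_j(v)|\leq16R_i\,\E_u|\xi_j|+12\,\E_u|\dot\Delta|$, and so
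\[
r_j^2\big(\gamma_j(u)-\gamma_j(v)\big)^2\leq512R_i^2\,\E_u\xi_j^2+288\,\E_u\dot\Delta^2.
\]
We multiply by $A_i(u,v)$ and sum over all near pairs $(u,v)$. Since $c_i$ and $\omega_j$ are independent under $\E_u$, the result is at most $512R_i^2\bar I_j+288J_{ij}$.

By \eqref{eq.far} and $r_j\leq1$, the pairs with $d(u,v)>R_i$ contribute at most $4Ne^{-8L}\|\gamma_j\|_2^2\leq R_i^2\bar I_j$, where we used $R_i\geq2^{-L}$. Adding the two contributions completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.H}]
We treat the three claims in turn.
\smallskip

\emph{Proof of (i).} It suffices to show that $\ddot H\geq0$ at each point of $\mathcal K$ and in each direction. Let $H^\circ$ be the sum of the first two terms in \eqref{eq.H}, and put
\[
g:=\dot m-\eta\sum_{j=1}^Lr_j\gamma_j.
\]
By Lemma~\ref{lem.Q} and \eqref{eq.geometric},
\begin{equation}\label{eq.H0}
\ddot H^\circ\geq-2\ip{\dot\lambda}g+\frac\eta2\sum_{j=0}^Lr_jq_j-14\eta I.
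\end{equation}
Let $g_j:=\EE[g(u)\mid\omega_j]$ for $0\leq j\leq L$ and $g_{L+1}:=0$, so that $g(u)=\sum_{j=0}^L(g_j-g_{j+1})$. The difference $g_j-g_{j+1}$ is the conditional expectation of $g(u)-g_{j+1}$ given $\omega_j$. Hence it is a function of $\omega_j$, and $\EE(g_j-g_{j+1})^2\leq\mathcal V_{j+1}(g)$. The Cauchy--Schwarz inequality gives
\[
2\ip{\dot\lambda}g\leq2\sum_{j=0}^L\sqrt{q_j\mathcal V_{j+1}(g)}
\leq\frac\eta2\sum_{j=0}^Lr_jq_j+\frac4\eta\sum_{i=1}^{L+1}\frac{\mathcal V_i(g)}{r_i}.
\]
To bound the last sum, we use
\[
\mathcal V_i(g)\leq2\mathcal V_i(\dot m)+2\eta^2L\sum_{j=1}^Lr_j^2\,\mathcal V_i(\gamma_j).
\]
By \eqref{eq.V}, $\mathcal V_i(\dot m)\leq J_{i,L+1}$ for $i\leq L$. Two geometric series, one for $R_i\leq r_j$ and one for $R_i>r_j$, show that $\sum_i(r_j\wedge R_i)^2/r_i\leq40Lr_j$. Together with Lemma~\ref{lem.gamma} and \eqref{eq.geometric}, this turns \eqref{eq.H0} into
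\begin{align*}
\ddot H^\circ&\geq-\frac8\eta\sum_{i=1}^L\frac{J_{i,L+1}}{r_i}-\frac4\eta\|\dot m\|_2^2
-8\eta L\Big(513\cdot80\,LI+288\sum_{i<j\leq L}\frac{J_{ij}}{r_i}\Big)-14\eta I\\
&\geq-\frac{C_0}\eta\big(J+\|\dot m\|_2^2+I\big),
\end{align*}
where the second inequality uses $\eta L\leq1$. Since $C_1=40C_0$, Lemma~\ref{lem.Gamma} gives
\[
\ddot H^\circ+\frac{C_1L}\eta\,\ddot\Gamma\geq-\frac1\eta\Big((C_0+240C_1L^2)I+C_0\|\dot m\|_2^2+\frac{C_1L}N\|\dot d\|_2^2\Big).
\]
By \eqref{eq.Psi} and $C_2=400C_1$, the right-hand side is at least $-C_2L^2\ddot\Psi/\eta$. Hence $\ddot H\geq0$.
\smallskip

\emph{Proof of (ii).} We have $\partial Q_j/\partial\lambda(u)=2\,\E_uz_j$. Therefore
\[
x(u)=m(u)-\eta r_0\lambda(u)+y(u),\qquad y(u):=-\eta\sum_{j=1}^Lr_j\,\E_uz_j.
\]
The bounds in the supremum norm follow from $r_0=2^{-L}$ and $\sum_{j=0}^Lr_j\leq2$, and $x=m$ if $\lambda=0$. Moreover, $r_j|\E_uz_j-\E_vz_j|\leq8d(u,v)$. This is a consequence of \eqref{eq.density} if $d(u,v)\leq r_j/4$, and of $|z_j|\leq1$ otherwise. Thus $y$ is $8\eta L$-Lipschitz.
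\smallskip

\emph{Proof of (iii).} Put $\kappa:=C_2L^2/\eta$. We regard the exponents
\[
\nu_k(u,v):=b_k(v)-d(u,v)/r_k,
\]
which determine $A_k$ and $Z_k$, as independent variables, and we hold all other occurrences of $b$, $d$ and $m$ fixed. If $\varphi$ is a fixed function of $(u,\omega_j)$ with $j\geq1$, then the derivative of $\EE\varphi$ with respect to $\nu_k(u,v)$ vanishes for $k<j$. For $k\geq j$ it equals $\E_u[\varphi\,(\one_{\{c_k=v\}}-A_k(u,v))]$, which is at most $2\|\varphi\|_\infty A_k(u,v)$ in absolute value. This applies to the terms of $\Gamma$. It also applies to $Q_j$, with $\varphi=2\lambda(u)z_j-z_j^2$, because the variation of $z_j$ does not contribute by \eqref{eq.orth}. The second and third terms of \eqref{eq.H} thus have a total derivative of absolute value at most
\[
\Big(6\eta+\frac{80C_1L^2}\eta\Big)r_kA_k(u,v)\leq\frac\kappa4\,r_kA_k(u,v).
\]
The derivative of $\kappa\Psi$ is $\kappa r_kA_k(u,v)$. We conclude that
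\begin{equation}\label{eq.nu}
\frac34\,\kappa r_kA_k(u,v)\leq\frac{\partial H}{\partial\nu_k(u,v)}\leq\frac54\,\kappa r_kA_k(u,v).
\end{equation}

Next we show that, when $b$ is a minimizer,
\begin{equation}\label{eq.column}
s_k(v):=\sum_{u\in U}A_k(u,v)\leq3\quad\text{for all }k\text{ and }v.
\end{equation}
We have $\partial H/\partial b_k(v)=\sum_u\partial H/\partial\nu_k(u,v)-2\kappa r_k$. By \eqref{eq.nu} and optimality, $b_k(v)<0$ implies $s_k(v)\geq8/5$, while $b_k(v)>-2L$ implies $s_k(v)\leq8/3$. It is therefore enough to prove that $b_k>-2L$ everywhere. Let $v$ minimize $b_k+\log Z_k$ over $U$. By the symmetry of $d$, we have $A_k(u,v)\leq A_k(v,u)$ for all $u$, and so $s_k(v)\leq1$. This forces $b_k(v)=0$ and hence $Z_k(v)\geq1$. By the choice of $v$, we get $b_k(u)\geq-\log Z_k(u)\geq-\log N>-2L$ for every $u$, which proves \eqref{eq.column}.

Finally, let $S,S'\in\mathcal S$ differ in a single element $p\in V$. Then $D(S')-D(S)$ is the derivative of $H$ in the direction $(0,\delta_{S'}-\delta_S,0)$. In this direction,
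\[
|\dot d(u,v)|\leq\one_{\{u=p\}}+\one_{\{v=p\}},\qquad|\dot m|=\one_{\{p\}}.
\]
By \eqref{eq.nu} and \eqref{eq.column}, the variation of the exponents contributes at most $\frac54\kappa(1+3)L=5\kappa L$. The term $-\ip\lambda m$ contributes at most $1$, and the last two terms of $\Psi$ contribute at most $6\kappa$. It remains to consider the variation of the $\Delta_{ij}$ in $\Gamma$. Using \eqref{eq.column} once more, we find
\[
\EE|\dot\Delta_{ij}|\leq\EE\Big[\one_{\{u=p\}}+\one_{\{c_i=p\}}+2\sum_{k=j}^L2^{j-k-1}\one_{\{c_k=p\}}\Big]\leq10,
\]
so that this contribution is at most $20C_1L^2/\eta\leq\kappa$. Altogether, $|D(S')-D(S)|\leq5\kappa L+8\kappa\leq9\kappa L=K$. The general case follows by changing one element at a time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBS10} J.~Abernethy, P.~L.~Bartlett, N.~Buchbinder and I.~Stanton, A regularization approach to metrical task systems, \emph{Proc.\ ALT}, 2010.

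\bibitem{AGG20} C.~J.~Argue, A.~Gupta and G.~Guruganesh, Dimension-free bounds for chasing convex functions, \emph{Proc.\ COLT}, 2020.

\bibitem{AGGT21} C.~J.~Argue, A.~Gupta, G.~Guruganesh and Z.~Tang, Chasing convex bodies with linear competitive ratio, \emph{J.\ ACM} 68 (2021).

\bibitem{BEK19} E.~Bampis, B.~Escoffier and A.~Kononov, LP-based algorithms for multistage minimization problems, arXiv:1909.10354, 2019.

\bibitem{BBLS23} S.~Bhattacharya, N.~Buchbinder, R.~Levin and T.~Saranurak, Chasing positive bodies, \emph{Proc.\ FOCS}, 2023.

\bibitem{BLS92} A.~Borodin, N.~Linial and M.~E.~Saks, An optimal on-line algorithm for metrical task system, \emph{J.\ ACM} 39 (1992), 745--763.

\bibitem{BCR23} S.~Bubeck, C.~Coester and Y.~Rabani, The randomized $k$-server conjecture is false!, \emph{Proc.\ STOC}, 2023, 581--594.

\bibitem{BCLL21} S.~Bubeck, M.~B.~Cohen, J.~R.~Lee and Y.~T.~Lee, Metrical task systems on trees via mirror descent and unfair gluing, \emph{SIAM J.\ Comput.} 50 (2021).

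\bibitem{BLLS19} S.~Bubeck, Y.~T.~Lee, Y.~Li and M.~Sellke, Competitively chasing convex bodies, \emph{Proc.\ STOC}, 2019.

\bibitem{BNW25} N.~Buchbinder, J.~Naor and D.~Wajc, Chasing submodular objectives, and submodular maximization via cutting planes, arXiv:2511.13605, 2025.

\bibitem{CGW18} N.~Chen, G.~Goel and A.~Wierman, Smoothed online convex optimization in high dimensions via online balanced descent, \emph{Proc.\ COLT}, 2018.

\bibitem{Chr26} N.~Christianson, A linear lower bound for convex body chasing in every norm, arXiv:2610.32670, 2026.

\bibitem{CT80} M.~G.~Crandall and L.~Tartar, Some relations between nonexpansive and order preserving mappings, \emph{Proc.\ Amer.\ Math.\ Soc.} 78 (1980), 385--390.

\bibitem{FMV11} U.~Feige, V.~S.~Mirrokni and J.~Vondr\'ak, Maximizing non-monotone submodular functions, \emph{SIAM J.\ Comput.} 40 (2011), 1133--1153.

\bibitem{FRS18} D.~J.~Foster, A.~Rakhlin and K.~Sridharan, Online learning: sufficient statistics and the Burkholder method, \emph{Proc.\ COLT}, 2018.

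\bibitem{FL93} J.~Friedman and N.~Linial, On convex body chasing, \emph{Discrete Comput.\ Geom.} 9 (1993), 293--321.

\bibitem{HK12} E.~Hazan and S.~Kale, Online submodular minimization, \emph{J.\ Mach.\ Learn.\ Res.} 13 (2012), 2903--2922.

\bibitem{KMPS26} T.~Kesselheim, M.~Molinaro, K.~Patton and S.~Singla, Online algorithms via minimax and posterior matching, arXiv:2608.01616, 2026.

\bibitem{Lovasz83} L.~Lov\'asz, Submodular functions and convexity, in \emph{Mathematical Programming: The State of the Art}, Springer, 1983, 235--257.

\bibitem{MPX13} G.~L.~Miller, R.~Peng and S.~C.~Xu, Parallel graph decompositions using random shifts, \emph{Proc.\ SPAA}, 2013.

\bibitem{Murota03} K.~Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.

\bibitem{Razborov92} A.~A.~Razborov, On submodular complexity measures, in \emph{Boolean Function Complexity}, London Math.\ Soc.\ Lecture Note Ser.\ 169, 1992, 76--83.

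\bibitem{RZ21} R.~Robere and J.~Zuiddam, Amortized circuit complexity, formal complexity measures, and catalytic algorithms, \emph{Proc.\ FOCS}, 2021.

\bibitem{Sellke20} M.~Sellke, Chasing convex bodies optimally, \emph{Proc.\ SODA}, 2020.

\bibitem{She10} Y.~She, Sparse regression with exact clustering, \emph{Electron.\ J.\ Stat.} 4 (2010), 1055--1096.

\bibitem{Sinkhorn64} R.~Sinkhorn, A relationship between arbitrary positive matrices and doubly stochastic matrices, \emph{Ann.\ Math.\ Statist.} 35 (1964), 876--879.

\bibitem{Topkis78} D.~M.~Topkis, Minimizing a submodular function on a lattice, \emph{Oper.\ Res.} 26 (1978), 305--321.

\end{thebibliography}

\end{document}
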